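\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\id}{id}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
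\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\hG}{\widehat G}

\title[Kloosterman motives]{Finite-dimensionality of the Kloosterman motives of simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We lift the Kloosterman sheaves of Heinloth, Ng\^o and Yun to families of Chow motives, and prove the Kimura--O'Sullivan conjecture for these motives, for every simple adjoint group and in every positive characteristic. We deduce cases of the conjectures of Tate, Beilinson and Parshin.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a simple simply connected group over $\overline{\FF}_p$, and let $\hG$ be its Langlands dual group, which is adjoint. Generalising the work of Deligne and Katz on Kloosterman sums \cite{Katz}, Heinloth, Ng\^o and Yun \cite{HNY} constructed an $\ell$-adic $\hG$-local system $\Kl_{\hG}$ on $\GG_m$. It has regular unipotent monodromy at $0$ and is wildly ramified at $\infty$. They also computed its global monodromy. In particular \cite[Table 1]{HNY}, the geometric monodromy group is Zariski dense in $\hG$ under the assumption
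\begin{equation}\label{full}\tag{$\star$}
p \text{ is odd and } \hG \text{ has type } A_{2n},\ B_n\ (n\geq 4),\ C_n,\ G_2,\ F_4,\ E_7 \text{ or } E_8 .
\end{equation}

These local systems come from geometry, so one can ask whether the main conjectures on algebraic cycles hold for the underlying motives. A Chow motive $M$ is \emph{evenly finite-dimensional} if $\bigwedge^{n}M=0$ for some $n$. Kimura \cite{Kimura} and O'Sullivan conjectured that this holds whenever the cohomology of $M$ is even. The conjecture is known for motives of abelian type, that is, those generated by curves, and the cases established in the literature are of this kind (see \cite{Vial}). Kloosterman motives are in general not of abelian type (Remark \ref{rmk abelian}). In this paper, we prove the conjecture for them. Write $V_\lambda$ for the irreducible representation of $\hG$ with highest weight $\lambda$.

\begin{thm}\label{main thm}
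For every dominant weight $\lambda$ of $\hG$, there is a dualisable motive $\Kl_\lambda$ over $\GG_m$ with $\Qb$-coefficients, whose fibres are Chow motives and whose realisation is the local system attached to $\Kl_{\hG}$ and $V_\lambda$. These motives have the following properties.
\begin{enumerate}
\item (Theorem \ref{thm fd}) For all $p$ and $G$, and for every geometric point $t$ of $\GG_m$, we have
\[ \textstyle\bigwedge^{\dim V_\lambda+1}\Kl_{\lambda,t}=0 .\]
\item (Theorem \ref{thm generic}) Assume \eqref{full}. On the tensor category generated by the geometric generic fibres of the $\Kl_\lambda$, the Tate conjecture holds and homological and numerical equivalence agree. The resulting category of numerical motives is Tannakian with group $\hG$.
\item (Theorem \ref{thm finite fields}) Assume \eqref{full}, and let $m_\lambda$ be the multiplicity of the weight zero in $V_\lambda$. Then $\Kl_\lambda$ has a model over a finite field such that, for a set of closed points $a$ of density one, the Tate conjecture holds for $\Kl_{\lambda,a}$ and
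\[ \Hom(\one,\Kl_{\lambda,a}(j)[i])\simeq\begin{cases}\Qb^{\,m_\lambda}&\text{if } i=j=0,\\ 0&\text{otherwise.}\end{cases}\]
\end{enumerate}
\end{thm}

For the motives in the third statement, rational and numerical equivalence agree, as conjectured by Beilinson, and the higher Chow groups vanish, as conjectured by Parshin. The theorem concerns the motives $\Kl_\lambda$ themselves. We prove nothing about the other summands of the varieties in which they occur, or about the global cohomology of $\Kl_\lambda$ over $\GG_m$.

As in \cite{HNY}, the motives are Hecke eigenvalues, and so they are multiplicative under convolution. This alone does not make them finite-dimensional, because a monoidal functor which is not symmetric need not commute with exterior powers. If $E$ is an eigenvalue, then the symmetry of $E\boxtimes E$ obtained by commuting two Hecke operators differs from the usual one by an automorphism $R$. To show that $R$ is trivial $\ell$-adically, it is enough to look at one stalk. No such principle is known for motives.

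Our main tool is a criterion which replaces this principle (Theorem \ref{thm criterion}). It only asks that $R$ become unipotent when one of its two arguments tends to $0$. Partial traces of expressions in $R$ are endomorphisms of constant motives, so they can be computed at $0$, and the Nagata--Higman theorem turns the vanishing of these traces into the vanishing of an exterior power. The use of trace identities to prove nilpotence is due to Kimura \cite{Kimura} and Andr\'e--Kahn \cite{AK}, who start from a finite-dimensional object. Here finite-dimensionality is the conclusion. We check the criterion with Gaitsgory's degeneration of the affine Grassmannian to the affine flag variety \cite{Gaitsgory}, which is used in \cite{HNY} to find the monodromy at $0$.

We also need a small part of the motivic Satake equivalence, which is due to Richarz--Scholbach \cite{RS} and, with fusion, to Cass--van den Hove--Scholbach \cite{CHS}. We give a direct proof of the statements that we use. It follows the treatment of motives of semismall maps by de Cataldo--Migliorini \cite{dCM} and its extension to small maps of stacks by Hoskins--Pepin Lehalleur \cite{HPL}.

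\subsection*{Conventions and motivic background}

\subsubsection*{Stacks}
Until Section \ref{sec cycles}, the base field $k$ is algebraically closed of characteristic $p$. Stacks are algebraic and locally of finite type over $k$. We only push forward along representable morphisms of finite type, so pushforwards can be computed on smooth charts.

\subsubsection*{Categories of motives}
We write $\DM(X)$ for the triangulated category of \'etale motives over $X$ with $\Qb$-coefficients, defined for stacks by descent \cite[Appendix A]{Khan}. Its unit is $\one$, and $\{a\}:=(a)[2a]$. Motives pulled back from $\Spec k$ are called constant. We fix $\ell\neq p$ and an embedding $\Qb\subset\Ql$, and we use the following facts about motives over varieties.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M real} The pullbacks to geometric points are jointly conservative. Constructible motives have an $\ell$-adic realisation, which commutes with the six operations \cite{Ayoub,CDetale}.
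\item\label{M chow} If $\omega_W$ is the dualising motive of $W$, then $\Hom(\one,\omega_W\{-e\}[n])$ is the higher Chow group $\CH_e(W,-n)\otimes\Qb$ \cite[Corollary 8.12]{CDint}.
\item\label{M kunneth} The functors $f_!$ and $f_*$ commute with external products over $k$ \cite{JY}.
\item\label{M weights} Constructible motives carry a weight structure, for which $f_!$ and $f^*$ preserve weights $\leq0$, while $f_*$ and $f^!$ preserve weights $\geq 0$. Its heart over $k$ is the category of Chow motives \cite{Bondarko}.
\end{enumerate}

\subsubsection*{Finite-dimensional motives}
We use the following results of \cite{Kimura} and \cite[\S 9]{AK}. Evenly finite-dimensional motives are stable under sums, tensor products, duals and direct summands. If $M$ is such a motive and its realisation has dimension $n$, then $\bigwedge^{n+1}M=0$, and the numerically trivial endomorphisms of $M$ form a nilpotent ideal.

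\section{Deformed symmetries and finite-dimensionality}\label{sec criterion}

This section is independent of the geometry of $G$. Let $U=\GG_m$, let $j:U\to\Aff^1$ and $i:\{0\}\to\Aff^1$ be the inclusions, and put $\Psi=i^*j_*$. We fix a dualisable motive $E\in\DM(U)$, a point $t\in U(k)$ such that $M:=E_t$ is a Chow motive, and an automorphism $R$ of $E\boxtimes E$ over $U\times U$.

Consider a tensor product over $U$ of copies of $E$ and of the constant motive $M$. For two distinct factors $a$ and $b$, we let $R_{ab}$ be the automorphism which acts by $R$ on these factors, taken in this order. Here $R$ is pulled back along the map which sends $x\in U$ to $(x,x)$, $(x,t)$, $(t,x)$ or $(t,t)$, according to the nature of the two factors. For a sequence of signs $\epsilon\in\{\pm1\}^r$, we put
\begin{equation}\label{beta}
\beta_\epsilon:=(R_{01}^{\epsilon_1}-1)\cdots(R_{0r}^{\epsilon_r}-1)\in\End(E\otimes M^{\otimes r}),
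\end{equation}
where $E$ is the factor numbered $0$. We write $\tau_w$ for the usual action of a permutation $w$ on a tensor power, and $\Tr_c$ for the partial trace over a set $c$ of factors. The goal of the section is the following criterion.

\begin{thm}\label{thm criterion}
Suppose that there are integers $n,N\geq1$ with the following properties.
\begin{enumerate}[label=\emph{(\alph*)}]
\item For every $r$, there is an algebra homomorphism from the image of $\Qb[S_r]$ in $\End((\Qb^{\,n})^{\otimes r})$ to $\End(M^{\otimes r})$ which sends the transposition $(a,a+1)$ to $\tau_{(a,a+1)}R_{a,a+1}$.
\item For every $\epsilon\in\{\pm1\}^N$, we have $\Psi(\id_{E^\vee}\otimes\beta_\epsilon)=0$.
\end{enumerate}
Then $\bigwedge^{n+1}M=0$.
\end{thm}

We assume (a) and (b) for the rest of the section. By (a), we have $R_{ba}=R_{ab}^{-1}$ on $M^{\otimes r}$. Conjugation by $\tau_w$ permutes the $R_{ab}$, so the homomorphism in (a) has the form
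\begin{equation}\label{action}
w\longmapsto \tau_wu_w,\qquad\text{where $u_w$ is a product of automorphisms $R_{ab}$.}
\end{equation}

\subsection{Two lemmas on traces}

We first translate (b) into a statement about traces.

\begin{lemma}\label{lemma loop}
Let $P$ be a Chow motive and $\epsilon\in\{\pm1\}^N$. For every endomorphism $f$ of $E\otimes M^{\otimes N}\otimes P$ over $U$, we have $\Tr_0(f\circ(\beta_\epsilon\otimes\id_P))=0$.
\end{lemma}
\begin{proof}
Put $Q=M^{\otimes N}\otimes P$, and let $h$ be the partial trace. It is the composite
\[ Q\longrightarrow E^\vee\otimes E\otimes Q\xrightarrow{\ \id\otimes\beta_\epsilon\otimes\id\ }E^\vee\otimes E\otimes Q\xrightarrow{\ \id\otimes f\ }E^\vee\otimes E\otimes Q\longrightarrow Q .\]
As $\Psi$ commutes with tensoring by the constant dualisable motive $P$, we get $\Psi(h)=0$ from (b).

For any variety $X$, the pullback $\CH^*(X)\to\CH^*(X\times U)$ is surjective. Hence $h$ is the pullback of an endomorphism $h_0$ of the Chow motive $Q$. The natural map $Q\to\Psi(Q)\simeq Q\oplus Q(-1)[-1]$ is a split monomorphism which intertwines $h_0$ and $\Psi(h)$. Thus $h_0=0$.
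\end{proof}

The second lemma is a form of the Nagata--Higman theorem; see \cite{Procesi}. Let $S_{m+1}$ permute $\{0,\dots,m\}$, and let $\gamma$ be the $(m+1)$-cycle for which
\begin{equation}\label{cycle}
\Tr_{\{1,\dots,m\}}\bigl(\tau_\gamma\circ(1\otimes X_1\otimes\dots\otimes X_m)\bigr)=X_1\cdots X_m .
\end{equation}

\begin{lemma}\label{lemma NH}
For $m=2^n-1$, there is an identity $\tau_\gamma=\sum_w c_w\tau_w$ on $(\Qb^{\,n})^{\otimes(m+1)}$, with $c_w\in\Qb$, in which every $w$ has a cycle (possibly of length one) not containing $0$.
\end{lemma}
\begin{proof}
Consider the graded algebra generated by generic $n\times n$ matrices $X_1,\dots,X_m$ and by the traces of non-empty words in them. Let $J$ be the ideal generated by these traces. By the Cayley--Hamilton theorem, $x^n\in J$ for every $x$ without constant term. The Nagata--Higman theorem says that in a non-unital $\mathbb Q$-algebra satisfying $x^n=0$, any product of $2^n-1$ elements vanishes. Therefore $X_1\cdots X_m\in J$.

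Taking multilinear parts, we write $X_1\cdots X_m$ as a linear combination of multilinear monomials, each of which contains a trace. Such a monomial is the left side of \eqref{cycle} with $\gamma$ replaced by a permutation $w$, whose cycles not containing $0$ correspond to the traces. Finally, an endomorphism of $(\Qb^{\,n})^{\otimes(m+1)}$ is determined by its partial traces against all $1\otimes X_1\otimes\dots\otimes X_m$.
\end{proof}

\subsection{Proof of the criterion}

The identity of Lemma \ref{lemma NH} contains only one $(m+1)$-cycle. This lets us move all the automorphisms $R_{ab}$ into the other terms, where Lemma \ref{lemma loop} disposes of them.

\begin{prop}\label{prop nilpotent}
For $m=2^n-1$ and every $\epsilon\in\{\pm1\}^{mN}$, the fibre of $\beta_\epsilon$ at $t$ is zero.
\end{prop}
\begin{proof}
By (a) and \eqref{action}, we have $\tau_\gamma u_\gamma=\sum_wc_w\tau_wu_w$ on $M^{\otimes(m+1)}$. Hence
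\begin{equation}\label{key}
\tau_\gamma=\sum_wc_w\tau_wv_w,
\end{equation}
where $v_w=u_wu_\gamma^{-1}$ is again a product of automorphisms $R_{ab}$.

Cut $\epsilon$ into $m$ consecutive blocks of length $N$. For each $a\in\{1,\dots,m\}$, we adjoin $N$ new factors $M$. We let $\beta_a$ be the endomorphism \eqref{beta} for the $a$-th block, acting on the factor $a$ and on these $N$ new factors. The $\beta_a$ commute with each other. Now multiply \eqref{key} on the right by $\beta_1\cdots\beta_m$ and apply $\Tr_{\{1,\dots,m\}}$. By \eqref{cycle}, the left side becomes the fibre of $\beta_\epsilon$ at $t$.

It remains to show that each term on the right becomes zero. Let $c$ be a cycle of $w$ not containing $0$, and write $w=w'c$, where $w'$ fixes the elements of $c$. Since $\Tr_c$ commutes with multiplication by $\tau_{w'}$, it suffices to prove that
\begin{equation}\label{loop}
\Tr_c(\tau_c\,v_w\,\beta_1\cdots\beta_m)=0 .
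\end{equation}
Replace $M$ by $E$ in the factors belonging to $c$, and keep all other factors constant. Then $\tau_c$, the $R_{ab}$ and the $\beta_a$ are all defined over $U$. After choosing an expression of $v_w$ as a product, the left side of \eqref{loop} becomes the fibre at $t$ of a partial trace over $U$. Choose $a\in c$, move $\beta_a$ to the right end of the product, and first take the trace over $c\setminus\{a\}$. What remains is $\Tr_a(f\circ\beta_a)$ for some endomorphism $f$. This is zero by Lemma \ref{lemma loop}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm criterion}]
Let $I\subset\End(M^{\otimes(n+1)})$ be the non-unital algebra generated by the elements $R_{ab}-1$. We claim that $I$ is nilpotent.

In a word of length $(n+1)mN$ in these generators, some index $a$ occurs in $r\geq mN$ letters. The word then has the form
\[ B_0\,(R_{ab_1}^{\epsilon_1}-1)\,B_1\cdots(R_{ab_r}^{\epsilon_r}-1)\,B_r,\]
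where the $B_l$ do not involve the factor $a$. Adjoin new factors $1',\dots,r'$, and substitute
\[ R_{ab_l}^{\epsilon_l}-1=\Tr_{l'}\bigl(\tau_{(b_l,l')}(R_{al'}^{\epsilon_l}-1)\bigr).\]
The element $R_{al'}^{\epsilon_l}-1$ commutes with $B_0,\dots,B_r$ and with the transpositions $\tau_{(b_s,s')}$ for $s\neq l$. So the word equals
\[ \Tr_{\{1',\dots,r'\}}\bigl(B_0\tau_{(b_1,1')}B_1\cdots\tau_{(b_r,r')}B_r\cdot(R_{a1'}^{\epsilon_1}-1)\cdots(R_{ar'}^{\epsilon_r}-1)\bigr).\]
This vanishes by Proposition \ref{prop nilpotent}, which proves the claim.

Let $e$ be the projector onto $\bigwedge^{n+1}M$, so that $e\tau_w=\operatorname{sgn}(w)e$. The antisymmetriser of $S_{n+1}$ is zero on $(\Qb^{\,n})^{\otimes(n+1)}$. By (a), we obtain
\[ 0=e\sum_{w\in S_{n+1}}\operatorname{sgn}(w)\tau_wu_w=e\sum_{w\in S_{n+1}}u_w .\]
The last sum lies in $(n+1)!+I$, so it is invertible. Hence $e=0$.
\end{proof}

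\section{Hecke stacks and motives}\label{sec hecke}

\subsection{The moduli stack}

Following \cite[\S1]{HNY}, we put an Iwahori level structure at $0\in\PP^1$. At $\infty$, we use the pro-unipotent radical $I(1)$ of the opposite Iwahori subgroup. We fix a homomorphism $\phi:I(1)\to\GG_a$ which is a sum of non-zero linear forms on all the simple affine root groups, and a non-trivial character $\psi$ of $\FF_p$.

We encode the character $\psi\circ\phi$ by a gerbe, as Yun does for a quadratic character in \cite{Yun}. Consider the central extension
\[ \widetilde I(1)=\{(g,z)\in I(1)\times\GG_a:\ z^p-z=\phi(g)\}\]
of $I(1)$ by $\FF_p$. Let $\cB$ be the stack of $G$-bundles on $\PP^1$ with Iwahori level at $0$ and $\widetilde I(1)$-level at $\infty$. It is a smooth $\FF_p$-gerbe over the stack denoted $\mathrm{Bun}_{G(0,1)}$ in \cite{HNY}.

For a variety $T$ over $\Aff^1$, the Hecke stack $\Hk_T$ classifies a point $x$ of $T$, two objects of $\cB$, and an isomorphism between them away from the image of $x$. It has two projections
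\[ \cB\times T\xleftarrow{\ h_1\ }\Hk_T\xrightarrow{\ h_2\ }\cB\times T .\]
Locally for the smooth topology, each projection is a base change of the ind-proper family over $\Aff^1$ constructed in \cite{Gaitsgory}. This family is $\Gr\times U$ over $U=\GG_m$, where $\Gr$ is the affine Grassmannian, and its fibre at $0$ is the affine flag variety.

\begin{defn}
A \emph{kernel} over $T$ is a constructible motive on a bounded closed substack of $\Hk_T$ on which the automorphisms $\FF_p$ act trivially. A bounded invariant part of $\Hk_T$ maps smoothly to the quotient of the corresponding part of the above family by a finite-dimensional quotient of the positive loop group. We call a kernel \emph{local} if it is pulled back from such a quotient stack.
\end{defn}

A kernel $K$ defines a $\DM(T)$-linear functor $H_K=h_{1!}(K\otimes h_2^*(-))$ on $\DM(\cB\times T)$. Composition of modifications gives the convolution product $*$, and base change makes $K\mapsto H_K$ a monoidal functor. One can also convolve kernels at two independent points $x$ and $y$. The result lives on the stack $\Hk^{(2)}$ of modifications supported at $x$ and $y$.

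\subsection{Convolution and fusion}

The orbit $\Gr_\lambda$ has even dimension, because $G$ is simply connected. Let $Z$ be a twisted product of such orbits, of dimension $2d_Z$, with its convolution map $f:Z\to\Gr$. By the semismallness of convolution \cite[Lemma 4.4]{MV}, the fibres of $f$ over $\Gr_\nu$ have dimension at most $d_Z-\frac12\dim\Gr_\nu$. For two such products, it follows that
\begin{equation}\label{semismall}
\dim(Z\times_{\Gr}Z')\leq d_Z+d_{Z'} .
\end{equation}
We use the same letters for the corresponding stacks of iterated modifications, mapping to $\Hk_t$ for some $t\in U(k)$, or to the stack $\Hk^{(2)}$ over $U\times U$.

In each of these settings, let $\cK_!$ be the class of iterated extensions of motives $f_!\one\{a\}$ with $a\geq d_Z$. Let $\cK_*$ be the class of iterated extensions of motives $f_*\one\{a\}$ with $a\leq d_Z$. A convolution is a proper pushforward of a motive which is locally an external product. By \ref{M kunneth}, both classes are therefore stable under convolution of local kernels built in this way.

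The next proof rests on the vanishing of higher Chow groups in codimension zero, as in \cite[\S2.2]{HPL}.

\begin{prop}\label{prop hom}
Let $K\in\cK_!$ and $K'\in\cK_*$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item On $\Gr$, the realisation identifies $\Hom(K,K')\otimes_{\Qb}\Ql$ with the corresponding space of $\ell$-adic morphisms.
\item On $\Hk_t$, the realisation is injective on $\Hom(K,K')$.
\item On $\Hk^{(2)}$, restriction to the locus $x\neq y$ is bijective on $\Hom(K,K')$.
\end{enumerate}
\end{prop}
\begin{proof}
First take $K=f_!\one\{a\}$ and $K'=f'_*\one\{a'\}$. Let $W$ be the fibre product of $f$ and $f'$, and put $e=\dim Z'+a-a'$. Since $Z'$ is smooth, adjunction and base change give
\[ \Hom(K,K'[n])\simeq\Hom(\one,\omega_W\{-e\}[n]).\]
By \eqref{semismall}, we have $\dim W\leq e$ in cases (i) and (ii). In case (iii), the part of $W$ over the diagonal has dimension less than $e$.

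For a variety $W$ of dimension at most $e$, the group above vanishes for $n\neq0$ by \ref{M chow}. For $n=0$, it has a basis given by the $e$-dimensional components. The $\ell$-adic group vanishes for $n<0$ and has the same basis for $n=0$. If $W$ is a stack, we take the limit over its smooth charts. We find that both theories vanish for $n<0$, that the realisation is injective for $n=0$, and that the motivic groups vanish for all $n$ if $\dim W<e$.

In case (i), the realisation is thus bijective for $n\leq0$ and injective for $n=1$, after extension of scalars. In case (ii), both sides vanish for $n<0$ and the realisation is injective for $n=0$. In case (iii), the localisation sequence shows that restriction is bijective for all $n$. By the five lemma, each of these properties passes to extensions in $K$ and in $K'$.
\end{proof}

Let $\mu$ be the coroot of the highest root of $G$, and put $V=V_\mu$. This is the quasi-minuscule representation of $\hG$. It is faithful and self-dual, so every $V_\lambda$ occurs in a tensor power of $V$. The Schubert variety $\Gr_{\leq\mu}$ is the union of $\Gr_\mu$, of dimension $2d$, and the base point. It has an equivariant resolution $\pi$, which is an isomorphism over $\Gr_\mu$. The exceptional divisor $D$ is a partial flag variety of $G$, and its conormal bundle is ample \cite[\S7]{NP}.

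\begin{lemma}\label{lemma S}
The equivariant motive $\pi_*\one\{d\}$ has a direct summand $S$ which lies in $\cK_!\cap\cK_*$ and whose realisation is the intersection complex $\IC_\mu$.
\end{lemma}
\begin{proof}
We work on the quotient of $\Gr_{\leq \mu}$ by a jet group of $G$. Let $\iota$ be the inclusion of the base point, and put $P=\pi_*\one\{d\}$ and $A^s=\CH^s(D)\otimes\Qb$. The variety $D$ is cellular, and all classes in $A^s$ lift to equivariant classes. Therefore
\[ \iota^!P\simeq\bigoplus_sA^{s-1}\otimes\one\{d-s\},\qquad \iota^*P\simeq\bigoplus_sA^{s}\otimes\one\{d-s\}.\]
There are no non-zero maps $\one\{a\}\to\one\{b\}$ with $b<a$, so the natural map $\iota^!P\to\iota^*P$ is triangular. Its diagonal blocks $c_s:A^{s-1}\to A^s$ are given by the Chern class of the normal bundle of $D$. By the hard Lefschetz theorem, $c_s$ is injective for $s\leq d$ and surjective for $s\geq d$.

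Put $Q=\bigoplus_s\operatorname{im}(c_s)\otimes\one\{d-s\}$. Linear splittings give maps $Q\to\iota^!P$ and $\iota^*P\to Q$ whose composite is unitriangular. By adjunction, $P\simeq S\oplus\iota_*Q$ for a motive $S$ with
\[ \iota^*S\simeq\bigoplus_{s<d}\operatorname{coker}(c_s)\otimes\one\{d-s\},\qquad \iota^!S\simeq\bigoplus_{s>d}\ker(c_s)\otimes\one\{d-s\}.\]
On $\Gr_\mu$, we have $S\simeq\one\{d\}$. The two localisation triangles show that $S\in\cK_!\cap\cK_*$. The stalk and costalk of the realisation lie in negative and positive degrees respectively, which characterises $\IC_\mu$.
\end{proof}

We also write $S$ for the resulting local kernel over $U$, and $S_t$ for its fibre at $t$.

\begin{prop}\label{prop fusion}
The following statements hold.
\begin{enumerate}[label=\emph{(\roman*)}]
\item There are motives $S_\lambda$ on $\Gr$ with realisation $\IC_\lambda$, such that $S_0$ is the unit at the base point and $S^{*r}\simeq\bigoplus_\lambda S_\lambda^{\oplus[V^{\otimes r}:V_\lambda]}$ on $\Gr$ for all $r$.
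\item The tautological isomorphism $S_x*S_y\simeq S_y*S_x$ over $x\neq y$ extends uniquely to an isomorphism over $U\times U$.
\item Let $\sigma\in\End(S_t*S_t)$ be the fibre of this isomorphism at $(t,t)$. The endomorphisms $\id*\,\sigma*\id$ of $S_t^{*r}$ satisfy every algebraic relation satisfied by the adjacent transpositions on $V^{\otimes r}$.
\end{enumerate}
\end{prop}
\begin{proof}
Under the geometric Satake equivalence \cite{MV}, the realisation of $S^{*r}$ corresponds to $V^{\otimes r}$. By Proposition \ref{prop hom} (i), we have $\Hom(S^{*r},S^{*s})\otimes\Ql\simeq\Hom_{\hG}(V^{\otimes r},V^{\otimes s})$ for all $r,s\geq0$. As $\Qb$ is algebraically closed, the isotypic decompositions lift, compatibly for all $r$. This proves (i).

For (ii), apply Proposition \ref{prop hom} (iii) to the isomorphism, to its inverse and to their composites.

The $\ell$-adic extension across the diagonal is also unique, and it defines the commutativity constraint of the Satake category \cite[\S5]{MV}. No sign correction is needed, since all orbits have even dimension. So $\sigma$ realises to the transposition of $V\otimes V$, and (iii) follows from Proposition \ref{prop hom} (ii).
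\end{proof}

\section{The Kloosterman motives}\label{sec kloosterman}

\subsection{Hecke eigenvalues}

The group $\FF_p$ acts naturally on every motive over $\cB\times T$. Let $\DM(\cB\times T)_\psi$ be the direct factor of the category on which it acts by $\psi$. For a simple affine reflection $s$, let $\pi_s:\cB\to\cB_s$ be the $\PP^1$-bundle obtained by enlarging the level at $0$ to the minimal parahoric subgroup attached to $s$.

By the Birkhoff decomposition \cite[Proposition 1.1]{HNY}, the geometric points of $\cB$ are indexed by the affine Weyl group. The identity gives an open immersion $\kappa:B\FF_p\to\cB$. We put $F=\kappa_!\one_\psi$, where $\one_\psi$ is the Artin motive on $B\FF_p$ given by $\psi$. The following lemma is the motivic form of the cleanness property of \cite[\S2]{HNY}.

\begin{lemma}\label{lemma clean}
For every variety $T$, the functor $Q\mapsto F\boxtimes Q$ is an equivalence $\DM(T)\simeq\DM(\cB\times T)_\psi$. Moreover, $F\simeq\kappa_*\one_\psi$, and $\pi_{s!}F=0$ for every $s$.
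\end{lemma}
\begin{proof}
For $w\neq1$, the automorphism group of the point $w$ of $\mathrm{Bun}_{G(0,1)}$ contains a simple affine root subgroup of $I(1)$. As $\phi$ is non-zero on it, its preimage in $\widetilde I(1)$ is a copy of $\GG_a$, with coordinate $z$, which contains $\FF_p$. By homotopy invariance, $\FF_p$ acts trivially on the fibre at $w$ of any motive. By \ref{M real}, the objects of $\DM(\cB\times T)_\psi$ therefore vanish outside $B\FF_p\times T$. This gives the first two statements, since $\DM(B\FF_p\times T)_\psi\simeq\DM(T)$ by \'etale descent.

The points $1$ and $s$ have the same image in $\cB_s$. So every point of $\cB_s$ is the image of some $w\neq1$, and the same argument gives $\DM(\cB_s)_\psi=0$.
\end{proof}

For a kernel $K$ over $T$, the functor $H_K$ preserves $\DM(\cB\times T)_\psi$. By the lemma, we can define $E(K)\in\DM(T)$ by
\[ H_K(F\boxtimes\one)\simeq F\boxtimes E(K).\]
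The functor $K\mapsto E(K)$ is exact and $\DM(T)$-linear, and it commutes with pullback in $T$. It is monoidal, because a linear endofunctor of $\DM(T)$ is the tensor product with its value on $\one$.

Suppose that $T=U$. The fibre of $h_1$ over the \'etale chart $\Spec k\to B\FF_p\subset\cB$ is $\Gr\times U$. Restricting to this chart gives
\begin{equation}\label{formula}
E(K)\simeq\mathrm{pr}_{U!}\bigl((K\otimes h_2^*(F\boxtimes\one))|_{\Gr\times U}\bigr).
\end{equation}
The right side makes sense for any motive on $\Gr$ with bounded support.

\begin{defn}
The \emph{Kloosterman motive} $\Kl_\lambda\in\DM(U)$ is the value of \eqref{formula} on $S_\lambda$. We put $E=E(S)=\Kl_\mu$.
\end{defn}

The realisation of $F$ is the automorphic sheaf of \cite{HNY}, viewed on the gerbe. So the realisation of $\Kl_\lambda$ is its eigenvalue for the Hecke operator of $\IC_\lambda$. By \cite[Theorem 1]{HNY}, this is the local system attached to $\Kl_{\hG}$ and $V_\lambda$, with the two projections of the Hecke stack ordered accordingly. Proposition \ref{prop fusion} (i) gives
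\begin{equation}\label{decomposition}
E^{\otimes r}\simeq\bigoplus_\lambda\Kl_\lambda^{\oplus[V^{\otimes r}:V_\lambda]},\qquad\Kl_0=\one .
\end{equation}

\begin{lemma}\label{lemma pure}
The motive $\Kl_\lambda$ is dualisable, and its fibre at any $t\in U(k)$ is a Chow motive.
\end{lemma}
\begin{proof}
By \eqref{decomposition} and Lemma \ref{lemma S}, it is enough to treat $E'=E(\pi_*\one\{d\})$. The resolution $\pi$ defines a correspondence with smooth proper projections $\tilde h_1$ and $\tilde h_2$ to $\cB\times U$. Under the equivalence of Lemma \ref{lemma clean}, tensoring with $E'$ is the functor $\tilde h_{1!}\tilde h_2^*\{d\}$. Its right adjoint $\tilde h_{2*}\tilde h_1^!\{-d\}$ satisfies the projection formula for motives over $U$, because $\tilde h_1$ is smooth and $\tilde h_2$ is proper. Hence $E'$ is dualisable.

On every smooth chart of $\cB$, the motive $F\simeq\kappa_!\one_\psi\simeq\kappa_*\one_\psi$ has weight zero by \ref{M weights}. Smooth pullback and proper pushforward preserve this property. Applying this to the fibre of the correspondence at $t$, we see that $E'_t$ has weight zero.
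\end{proof}

Applying the isomorphism of Proposition \ref{prop fusion} (ii) to $F$ gives an isomorphism $E_x\otimes E_y\to E_y\otimes E_x$ over $U\times U$. We write it as $\tau R$, where $\tau$ is the usual symmetry and $R$ is an automorphism of $E\boxtimes E$. After fixing $t\in U(k)$ and putting $M=E_t$, we are in the situation of Section \ref{sec criterion}.

\subsection{Degeneration to the point with Iwahori level}

Let $K$ be a kernel over a variety $T$ which maps to $\Aff^1\setminus\{t\}$. Modifications at disjoint points commute, so there is a tautological isomorphism $K*S_t\simeq S_t*K$. Applying it to $F$ gives an isomorphism
\[ \tau R_K:E(K)\otimes M\longrightarrow M\otimes E(K).\]
The automorphism $R_K$ of $E(K)\otimes M$ is natural in $K$. It is compatible with pullback in $T$, and with tensoring $K$ by a motive over $T$. For $K=S$, it is the restriction of $R$ to $(U\setminus\{t\})\times\{t\}$. We define $\beta_{\epsilon,K}\in\End(E(K)\otimes M^{\otimes r})$ by \eqref{beta}, with $R_K$ in place of $R$.

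\begin{prop}\label{prop iwahori}
Let $K$ be a local kernel over the point $0$. Then there is an integer $N\geq 1$ such that $\beta_{\epsilon,K}=0$ for all $\epsilon\in\{\pm1\}^N$.
\end{prop}
\begin{proof}
Call a kernel over $0$ \emph{unipotent} if it has the stated property. The naturality of $\beta_{\epsilon,K}$ has two consequences.
\begin{enumerate}[label=(\roman*)]
\item If $K'$ is unipotent and a map $K'\to K$ induces a split epimorphism $E(K')\to E(K)$, then $K$ is unipotent.
\item If $K'\to K\to K''$ is a distinguished triangle, and $K'$ and $K''$ are unipotent with exponents $N'$ and $N''$, then $K$ is unipotent with exponent $N'+N''$. Indeed, the product of the last $N''$ factors of $\beta_{\epsilon,K}$ lifts to $E(K')\otimes M^{\otimes(N'+N'')}$, which is killed by the product of the first $N'$ factors.
\end{enumerate}

For $w$ in the affine Weyl group, let $\Delta_w$ be the extension by zero of $\one$ from the locus of modifications in relative position $w$. We claim that $\Delta_w\otimes Q$ is unipotent for every constant constructible motive $Q$. For $w=1$, the automorphism $R_{\Delta_1\otimes Q}$ is the identity. Suppose that $ws>w$, and let $C_s$ be the kernel given by $\one$ on $\cB\times_{\cB_s}\cB$. There is a distinguished triangle
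\[ \Delta_{ws}\longrightarrow\Delta_w*C_s\longrightarrow\Delta_w .\]
By Lemma \ref{lemma clean}, we have $H_{C_s}(F)=\pi_s^*\pi_{s!}F=0$, and so $E(\Delta_w*C_s)=0$. Thus the map $\Delta_w\otimes Q[-1]\to\Delta_{ws}\otimes Q$ induces an isomorphism on $E$. The claim follows from (i) by induction on the length.

The kernel $K$ is pulled back from $[J\backslash Y]$, where $Y$ is a closed finite union of Schubert cells and $J$ is a finite-dimensional quotient of the Iwahori subgroup. Let $\rho:\cB^+\to\cB$ be the associated $J$-torsor, and consider the counit
\[ K':=K\otimes h_1^*\rho_!\rho^!\one\longrightarrow K .\]
On $E$, it induces the map $M(J)\otimes E(K)\to E(K)$, where $M(J)$ is the homological motive of $J$. Any $k$-point of $J$ splits this map. By (i), it suffices to treat $K'$.

By the projection formula, $K'$ is a twist of the $!$-pushforward of the pullback of $K$ to $\cB^+\times Y$. This pullback comes from a $J$-equivariant motive on $Y$. An orbit map from $J$ onto a Schubert cell has a section, so the equivariant motive is constant on each cell, say with value $Q_w$. Hence $K'$ is an iterated extension of the kernels $\Delta_w\otimes Q_w\otimes h_1^*\rho_!\rho^!\one$. Since $J$ is connected and solvable, $\rho$ is a composite of $\GG_m$-torsors and affine space bundles. So $\rho_!\rho^!\one$ is an iterated extension of constant motives $\one(a)[b]$. We conclude by the claim and (ii).
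\end{proof}

We now have what is needed for the first part of Theorem \ref{main thm}.

\begin{thm}\label{thm fd}
For every dominant weight $\lambda$ and every geometric point $t$ of $\GG_m$, the Chow motive $\Kl_{\lambda,t}$ satisfies $\bigwedge^{\dim V_\lambda+1}\Kl_{\lambda,t}=0$.
\end{thm}
\begin{proof}
The construction commutes with extension of the algebraically closed field $k$, so we may assume that $t\in U(k)$. By \eqref{decomposition}, it suffices to show that $M=E_t$ is evenly finite-dimensional. We check the hypotheses of Theorem \ref{thm criterion}.

The monoidal functor $E$ sends the endomorphisms $\id*\,\sigma*\id$ of $S_t^{*r}$ to the endomorphisms $\tau_{(a,a+1)}R_{a,a+1}$ of $M^{\otimes r}$. So (a) holds with $n=\dim V$, by Proposition \ref{prop fusion} (iii).

For (b), we remove $t$ from $U$ and from $\Aff^1$, which does not change $\Psi$. Consider the local kernel $K=E^\vee\otimes S$. It satisfies $E(K)=E^\vee\otimes E$ and $\beta_{\epsilon,K}=\id_{E^\vee}\otimes\beta_\epsilon$. We write $j$ and $i$ also for their base changes. By smooth base change, $j_*K$ is a local kernel over $\Aff^1\setminus\{t\}$.

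We claim that the natural map $E(j_*K)\to j_*E(K)$ is an isomorphism. Trivialise the second bundle to sufficiently high order at the point of modification. The resulting smooth cover of a bounded part of the Hecke stack maps smoothly to the product of $\cB$ with a part of Gaitsgory's family. On this cover, $h_2^*F$ comes from the first factor and $K$ comes from the second. By \ref{M kunneth}, the map $j_*K\otimes h_2^*F\to j_*(K\otimes h_2^*F)$ is therefore invertible. The claim follows because $h_1$ is proper on the support.

The isomorphism $E(j_*K)\simeq j_*E(K)$ is the unit of adjunction, and $R_{j_*K}$ restricts to $R_K$. So it identifies $R_{j_*K}$ with $j_*R_K$. Pulling back to $0$, we identify $\Psi(\beta_{\epsilon,K})$ with $\beta_{\epsilon,i^*j_*K}$. Thus (b) follows from Proposition \ref{prop iwahori}.
\end{proof}

\section{Algebraic cycles on Kloosterman motives}\label{sec cycles}

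From now on, we take $k=\overline{\FF}_p$ and assume \eqref{full}, so that the geometric monodromy of $\Kl_{\hG}$ is Zariski dense. The summands $\Kl_0$ in \eqref{decomposition} then account for all invariants of $\hG$ in $V^{\otimes r}$. We begin with a geometric generic point $\eta$ of $\GG_m$. Let $\mathcal T$ be the category of direct summands of finite sums of tensor powers of $E_\eta$. It contains all the motives $\Kl_{\lambda,\eta}$.

\begin{thm}\label{thm generic}
The category $\mathcal T$ is rigid, and homological and numerical equivalence agree on it. Every Tate class on an object of $\mathcal T$ is a $\Ql$-linear combination of algebraic classes. The realisation induces an equivalence of tensor categories
\[ \mathcal T_{\mathrm{num}}\otimes_{\Qb}\Ql\simeq\mathrm{Rep}_{\Ql}(\hG).\]
\end{thm}
\begin{proof}
Put $M=E_\eta$. By \eqref{decomposition}, there are maps $u:\one^{\oplus b}\to M^{\otimes r}$ and $v:M^{\otimes r}\to\one^{\oplus b}$ with $vu=\id$, such that $uv$ realises to the projector onto $(V^{\otimes r})^{\hG}$.

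A Tate class is fixed by an open subgroup of the geometric fundamental group. This subgroup is still Zariski dense, because $\hG$ is connected. So the class is $\hG$-invariant, and it lies in the span of the components of $u$. This proves the statement on Tate classes. The class of any morphism $f:\one\to M^{\otimes r}$ is a Tate class, so $f$ is homologically equivalent to $uvf$. If $f$ is numerically trivial, then $vf=0$, and so $f$ is homologically trivial. Hence the quotient of $\Hom(\one,M^{\otimes r})$ by either equivalence relation is a $\Qb$-form of $(V^{\otimes r})^{\hG}$.

For $r=2$, we have $b=1$, and $u$ and $v$ define maps $M^\vee\to M$ and $M\to M^\vee$. Their realisations are isomorphisms, so both composites are homologically equivalent to non-zero scalars. By Theorem \ref{thm fd} and nilpotence, the composites are invertible. Thus $M\simeq M^\vee$, the category $\mathcal T$ is rigid, and $\Hom(M^{\otimes r},M^{\otimes s})\simeq\Hom(\one,M^{\otimes(r+s)})$. The previous paragraph now shows that the two equivalence relations agree on $\mathcal T$, and that the functor in the statement is fully faithful. Its image contains every $V_\lambda$.
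\end{proof}

\begin{rmk}\label{rmk abelian}
If $\hG$ has rank at least two, then $E_\eta$ is not of abelian type. Otherwise, $\hG$ would be a quotient of the connected monodromy group of an abelian variety over a finite extension of $k(\GG_m)$. By semistable reduction, the logarithm $L$ of the monodromy at a place above $0$ satisfies $L^2=0$ on $H^1$, so $\operatorname{ad}(L)^3=0$. But the image of $L$ in the Lie algebra of $\hG$ is regular nilpotent \cite[Theorem 1]{HNY}. Its adjoint action has a non-zero $(2h-2)$-th power, where $h\geq3$ is the Coxeter number.
\end{rmk}

Over a finite field, the Frobenius endomorphism produces further algebraic cycles. Once we know that these span the Tate classes, the last part of Theorem \ref{main thm} follows from finite-dimensionality by the argument of Geisser \cite{Geisser} and Kahn \cite{Kahn}.

\begin{thm}\label{thm finite fields}
For every $\lambda$, the motive $\Kl_\lambda$ has a model over $\GG_{m,\FF_q}$, for some $q$, with the following property. For a set of closed points $a$ of Dirichlet density one, there is a decomposition
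\[ \Kl_{\lambda,a}\simeq\one^{\oplus m_\lambda}\oplus Q_a\]
over the residue field of $a$, such that Frobenius has no eigenvalue $1$ on the realisation of $Q_a$, and $\Hom(\one,Q_a(j)[i])=0$ for all $i,j\in\mathbb Z$.
\end{thm}
\begin{proof}
We identify $\End(V)$ with $V\otimes V$. A homogeneous $\hG$-equivariant polynomial map $\End(V)\to V_\lambda$ is given by an equivariant linear map $V^{\otimes 2r}\to V_\lambda$. Similarly, one with values in $V_\lambda^\vee$ is given by an invariant linear form on $V^{\otimes 2r}\otimes V_\lambda$. By \eqref{decomposition}, these linear maps are spanned by realisations of morphisms $E^{\otimes2r}\to\Kl_\lambda$ and $E^{\otimes2r}\otimes\Kl_\lambda\to\one$. The polynomial maps form finitely generated modules over the ring of invariants, so we can choose finitely many such morphisms giving generators.

We also choose finitely many morphisms $\one\to E^{\otimes r}$, including a non-zero one with $r=2$, whose realisations have common stabiliser $\hG$ in $\mathrm{GL}(V)$. All these data descend to a finite field $\FF_q$, together with a presentation of $\Kl_\lambda$ as a summand of a tensor power of $E$. The arithmetic fundamental group then acts on $V$ and on $V_\lambda$ through a compact Zariski dense subgroup of $\hG(\Ql)$.

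Consider the elements $g\in\hG$ whose centraliser is a maximal torus $T_g$ and for which $V_\lambda^g=V_\lambda^{T_g}$. They form a set which contains a dense open subset stable under conjugation. The complement of this open subset has Haar measure zero in the monodromy group. By the Chebotarev density theorem, the Frobenius element $g$ at $a$ has both properties for a set of points $a$ of density one. We fix such a point.

The element $g\in V\otimes V$ is an algebraic class. Indeed, it is obtained from $\one\to E_a\otimes E_a$ by applying the Frobenius endomorphism to one factor. The conjugacy class $\hG/T_g$ of $g$ is closed in $\End(V)$. As $\hG$ is reductive, every $T_g$-invariant vector of $V_\lambda$ or of $V_\lambda^\vee$ is therefore the value at $g$ of an equivariant polynomial map. It follows that $V_\lambda^{T_g}$ and its dual are spanned by realisations of morphisms $\one\to\Kl_{\lambda,a}$ and $\Kl_{\lambda,a}\to\one$. These split off a summand $\one^{\oplus m_\lambda}$. Since $g$ is semisimple, it has no eigenvalue $1$ on the complement $Q_a$.

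Extension of scalars to $\overline{\FF}_p$ is faithful on Chow motives with rational coefficients, so $Q_a$ is evenly finite-dimensional by Theorem \ref{thm fd}. By nilpotence, its Frobenius endomorphism is killed by a power of its $\ell$-adic characteristic polynomial $\chi\in\Qb[X]$. The realisation of $Q_a$ lies in degree zero, so the roots of $\chi$ have absolute value one by Deligne's theorem. They are also different from $1$. On the other hand, the Frobenius endomorphism acts on $\Hom(\one,Q_a(j)[i])$ by $q_a^{\,j}$, where $q_a$ is the order of the residue field. As $\chi(q_a^{\,j})\neq0$ for every $j$, these groups vanish.
\end{proof}

By Quillen's computation of the $K$-theory of finite fields, $\Hom(\one,\one(j)[i])$ vanishes over a finite field unless $i=j=0$. This gives the formula in Theorem \ref{main thm} (3).

\begin{thebibliography}{99}

\bibitem{AK}
Y.~Andr\'e and B.~Kahn, \emph{Nilpotence, radicaux et structures mono\"idales}, with an appendix by P.~O'Sullivan, Rend. Sem. Mat. Univ. Padova \textbf{108} (2002), 107--291.

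\bibitem{Ayoub}
J.~Ayoub, \emph{La r\'ealisation \'etale et les op\'erations de Grothendieck}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{47} (2014), 1--145.

\bibitem{Bondarko}
M.~V. Bondarko, \emph{Weights for relative motives: relation with mixed complexes of sheaves}, Int. Math. Res. Not. IMRN (2014), no.~17, 4715--4767.

\bibitem{CHS}
R.~Cass, T.~van den Hove and J.~Scholbach, \emph{The geometric Satake equivalence for integral motives}, arXiv:2211.04832.

\bibitem{CDint}
D.-C. Cisinski and F.~D\'eglise, \emph{Integral mixed motives in equal characteristic}, Doc. Math., Extra vol. Merkurjev (2015), 145--194.

\bibitem{CDetale}
D.-C. Cisinski and F.~D\'eglise, \emph{\'Etale motives}, Compos. Math. \textbf{152} (2016), 556--666.

\bibitem{dCM}
M.~de Cataldo and L.~Migliorini, \emph{The Chow motive of semismall resolutions}, Math. Res. Lett. \textbf{11} (2004), 151--170.

\bibitem{Gaitsgory}
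D.~Gaitsgory, \emph{Construction of central elements in the affine Hecke algebra via nearby cycles}, Invent. Math. \textbf{144} (2001), 253--280.

\bibitem{Geisser}
T.~Geisser, \emph{Tate's conjecture, algebraic cycles and rational $K$-theory in characteristic $p$}, $K$-Theory \textbf{13} (1998), 109--122.

\bibitem{HNY}
J.~Heinloth, B.-C. Ng\^o and Z.~Yun, \emph{Kloosterman sheaves for reductive groups}, Ann. of Math. (2) \textbf{177} (2013), 241--310.

\bibitem{HPL}
V.~Hoskins and S.~Pepin Lehalleur, \emph{Voevodsky motives of stacks of coherent sheaves on a curve}, arXiv preprint, 2022.

\bibitem{JY}
F.~Jin and E.~Yang, \emph{K\"unneth formulas for motives and additivity of traces}, Adv. Math. \textbf{376} (2021), 107446.

\bibitem{Kahn}
B.~Kahn, \emph{\'Equivalences rationnelle et num\'erique sur certaines vari\'et\'es de type ab\'elien sur un corps fini}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{36} (2003), 977--1002.

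\bibitem{Katz}
N.~M. Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Annals of Mathematics Studies, vol. 116, Princeton University Press, 1988.

\bibitem{Khan}
A.~A. Khan, \emph{Virtual fundamental classes of derived stacks I}, arXiv:1909.01332.

\bibitem{Kimura}
S.-I. Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. \textbf{331} (2005), 173--201.

\bibitem{MV}
I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. (2) \textbf{166} (2007), 95--143.

\bibitem{NP}
B.-C. Ng\^o and P.~Polo, \emph{R\'esolutions de Demazure affines et formule de Casselman--Shalika g\'eom\'etrique}, J. Algebraic Geom. \textbf{10} (2001), 515--547.

\bibitem{Procesi}
C.~Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. \textbf{19} (1976), 306--381.

\bibitem{RS}
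T.~Richarz and J.~Scholbach, \emph{The motivic Satake equivalence}, Math. Ann. \textbf{380} (2021), 1595--1653.

\bibitem{Vial}
C.~Vial, \emph{Remarks on motives of abelian type}, Tohoku Math. J. (2) \textbf{69} (2017), 195--220.

\bibitem{Yun}
Z.~Yun, \emph{Motives with exceptional Galois groups and the inverse Galois problem}, Invent. Math. \textbf{196} (2014), 267--337.

\end{thebibliography}

\end{document}
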